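\documentclass[openany]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\mathbf e}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\frontmatter
\title{Flip-isomorphisms and torsion in the knot concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

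\begin{abstract}
Levine's homomorphism maps the knot concordance group $\cC$ onto the
algebraic concordance group
$\cG\cong\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty$.
It is an old question whether it splits, and whether a knot of order four
in $\cG$ can have finite order in $\cC$. We answer both questions in the
negative, in the smooth and in the topological category.

More generally, let $\delta$ be a symmetric irreducible Alexander
polynomial. The Fox--Milnor invariant, which is the exponent of $\delta$
modulo two, lifts to a homomorphism $\cC\to\Z$ unless the field
$\Q[t]/(\delta)$ contains an element $u$ with $u\bar u=-1$ and
$u^N=t^k$ for some $N\ge1$, $k\in\Z$. For the proof we attach
$\rho$-invariants to the invariant measures on the dual of the Alexander
module. Finite order forces a reduction of the resulting object to be
isomorphic to its flip, and an equidistribution argument restricts the
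eigenvalues of such a flip-isomorphism.
\end{abstract}
\maketitle

\mainmatter
\chapter*{Introduction}

{\bf Knots are oriented and lie in $S^3$. Slice discs are locally flat.}

We construct integer-valued concordance invariants whose parity is
determined by the Alexander polynomial. They restrict the algebraic
concordance classes that can contain a knot of finite order. Since smooth
discs are locally flat, all obstructions apply to smooth concordance too.

\section{Geometric and Algebraic Concordance}

Let $\cC$ be the knot concordance group. Let $\delta$ be a non-constant
symmetric irreducible factor of an Alexander polynomial, and let
$m_\delta(K)$ be its exponent in $\Delta_K$. Fox and Milnor \cite{FM}
showed that $m_\delta \bmod 2$ is a homomorphism on $\cC$. It factors
through Levine's surjection \cite{Le}
\[
 \cC\longrightarrow\cG\cong\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty .
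\]
The known torsion in $\cC$ comes from negative amphicheiral knots and has
order two. Whether there is any other is asked in
\cite[Problems 1.32 and 1.94]{Ki}. The obvious candidates are the knots of
order four in $\cG$, and a splitting of Levine's homomorphism would need
some of them to have order four in $\cC$. See the survey \cite{Li}.

The closest earlier work is that of Livingston and Naik \cite{LN1,LN2}.
Using the invariants of Casson and Gordon \cite{CG}, they proved that $K$
has infinite order if, for some prime $p\equiv3 \pmod 4$, the $p$-part of
the homology of its double branched cover is $\Z/p^{2i+1}$. This
hypothesis is not preserved by algebraic concordance, so it does not decide
the splitting question. Many particular knots of algebraic order two have
been treated with twisted Alexander polynomials \cite{Ta}, correction terms
\cite{JN,GRS} and von Neumann $\rho$-invariants \cite{Da}. The results
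below apply to every knot in a given algebraic concordance class.

\section{The Main Strategy}

The plan resembles Sixt's study of Kreck's surgery obstructions
\cite[Chapters 3 and 7]{Six}. He shows that an elementary obstruction is
stably isomorphic to its {\bf flip}, the obstruction of the reversed
cobordism. When linking forms are defined, this gives an isometry between
those of the two ends. He then obtains further obstructions by examining
the {\bf flip-isomorphisms} themselves. Our argument has two similar steps and borrows his terms, although
we use none of his theorems.

The algebraic concordance class of $K$ is carried by the Milnor form
$(V,b)$, a symplectic vector space with an isometry $t$. For this object
the first step fails: four copies of $(V,b)$ can have an invariant
lagrangian although $(V,b)\not\cong(V,-b)$. We therefore add a
{\bf weight}, a function $f$ on invariant measures on the Pontryagin dual
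of $V^*$. It is a $\rho$-invariant. On finite orbits it averages the
metabelian signature invariants of \cite{CG,Fr}, and on Haar measures it
gives those of \cite{COT}.

If $K_1\#\dots\#K_n$ is slice, the weights add up to zero on a lagrangian.
This functional equation is restrictive. Once the weighted forms are
broken into prime pieces, the lagrangian must be a sum of graphs, each of
which identifies one piece with the flip of another.

For the second step, the square of a flip-isomorphism preserves $f$. If it
were multiplicatively independent of $t$, its iterates would carry many
measures towards Haar measure, and $f$ would be constant. The linking forms
of the finite cyclic covers show that $f$ is not constant.

\section{The Results}

The field $E_\delta=\Q[t]/(\delta)$ has the involution $\bar t=t^{-1}$.
Call $\delta$ {\bf flippable} if there are $u\in E_\delta$, $N\geq1$ and
$k\in\Z$ with
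\[
 u\bar u=-1,\qquad u^N=t^k .
\]
The model case is $u^2=t$, which arises from strongly negative amphicheiral
knots \cite{HK}.

\begin{thm*}[See Theorem \ref{main}]
If $\delta$ is not flippable, there is a homomorphism
$h_\delta\colon\cC\to\Z$ such that for all knots $K$
\[
 h_\delta(K)\equiv m_\delta(K) \pmod 2,\qquad |h_\delta(K)|\le m_\delta(K).
\]
In particular, every knot with $m_\delta(K)$ odd has infinite order.
\end{thm*}

\begin{thm*}[See Theorem \ref{four}]
Every knot of order four in $\cG$ has infinite order in $\cC$. Levine's
homomorphism does not split, in either category.
\end{thm*}

The first theorem also excludes classes of order two. For quadratic
polynomials it is sharp.

\begin{cor*}[See Corollary \ref{quad}]
Let $k\neq0$. There is a knot of finite concordance order with Alexander
polynomial $kt^2-(2k+1)t+k$ if and only if $k$ or $4k+1$ is a square.
\end{cor*}

We do not prove that all torsion in $\cC$ has order two. Nor do we claim
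that every flippable polynomial belongs to a knot of finite order.

\section{The Contents}

{\bf Chapter \ref{measures}} provides the invariant measures.
{\bf Chapter \ref{algebra}} develops weighted forms and their
flip-isomorphisms. {\bf Chapter \ref{geometry}} constructs the weighted
form of a knot, and {\bf Chapter \ref{order}} deduces the results.
{\bf Appendix \ref{tools}} states the facts (A1)--(A6) that we quote from
the literature.

\chapter{Invariant Measures}\label{measures}

{\bf In Chapters \ref{measures}--\ref{geometry} the polynomial $\delta$ is
fixed and has no root on the unit circle. A module is a finite-dimensional
$\Q[t^{\pm1}]$-module annihilated by a power of $\delta$. We write
$\Lambda=\Z[t^{\pm1}]$ and $\e(x)=e^{2\pi ix}$.}

Section \ref{admsec} defines the measures on which weights will be
evaluated. Section \ref{codesec} describes characters by sequences of
integers, and Section \ref{smoothsec} uses this to construct measures that
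equidistribute.

\section{Admissible Measures}\label{admsec}

For a module $V$ let $V^*=\Hom_\Q(V,\Q)$. An endomorphism of $V$ and its
transpose are denoted by the same letter. Regard $V^*$ as a discrete group
and let $X(V)=\Hom(V^*,S^1)$ be its compact dual. The functor $X$ is
covariant and exact.

A {\bf measure on $V$} means a $t$-invariant Borel probability measure
$\mu$ on $X(V)$. It is determined by its Fourier transform
$\wh\mu(h)=\int\chi(h)\,d\mu(\chi)$, $h\in V^*$, and convergence means
pointwise convergence of $\wh\mu$. We write $u\mu$ for the push-forward
under a module map $u$. A measure on a submodule is also a measure on $V$.
For $Z\subset V$ let $\lambda_Z$ be the Haar measure of $X(Z)$. Thus
$\lambda_0$ is the point mass at the trivial character, and
$\lambda_Z*\lambda_{Z'}=\lambda_{Z+Z'}$.

Let $\pi\colon V\to V'$ be onto and let $\mu$ be a measure on $V'$. Define
$\pi^!\mu$ by extending $\wh\mu$ by zero from $V'^*$ to $V^*$. After a
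$\Q$-linear splitting of $\pi$ this is $\mu\times\lambda_{\ker\pi}$. The
map $\pi^!$ is continuous, and
\[
 \pi\pi^!\mu=\mu,\qquad \pi^!\pi\nu=\nu*\lambda_{\ker\pi}.
\]

\begin{defi}
A measure on $V$ is {\bf generic} if every non-zero element of the group
ring $\C[V^*]$, viewed as a function on $X(V)$, is non-zero almost
everywhere. It is {\bf admissible} if it is a generic measure on some
submodule of $V$.
\end{defi}

\begin{lem}\label{adm}
Haar measures are admissible. Admissibility is preserved by push-forwards,
convolutions and the maps $\pi^!$. If $\nu$ is generic on $V$ and $\mu$ is
any measure on $V$, then $\mu*\nu$ is generic.
\end{lem}

\begin{proof}
Finitely generated subgroups of $V^*$ are free, and a non-zero Laurent
polynomial is non-zero almost everywhere on a torus. So $\lambda_V$ is
generic. A surjection $V\to V'$ embeds $\C[V'^*]$ in $\C[V^*]$, so it
carries generic measures to generic measures. Products of generic measures
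are generic by Fubini's theorem. These facts give the second sentence. The
third follows from Fubini's theorem, since translates of a non-zero element
of $\C[V^*]$ are non-zero elements of $\C[V^*]$.
\end{proof}

\section{Lattices and Periodic Characters}\label{codesec}

The description of characters in this section is the homoclinic coding of
algebraic dynamics; compare \cite{LS}.

A {\bf lattice} is a $\Lambda$-submodule
$P=\bigoplus_a\Lambda e_a\cong\bigoplus_a\Lambda/(g_a)$ of $V^*$ which
spans $V^*$ over $\Q$, where the $g_a$ are powers of $\delta$. Lattices
exist by the structure theorem over $\Q[t^{\pm1}]$ and Gauss's lemma. Every
finitely generated $\Lambda$-submodule of $V^*$ lies in one of the lattices
$\frac1rP$.

For $h\in P$ let $|h|$ be the least number of terms $\pm t^je_a$ with sum
$h$. Put $|h|=\infty$ for $h\notin P$. If $h=\sum h_ae_a$, expand
\[
 h_a/g_a=\sum_{j\in\Z}\theta_{a,j}(h)\,t^j
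\]
on the unit circle. The coefficients are real and decay exponentially. A
different choice of the $h_a$ changes finitely many of them by integers.
Hence every bounded family of integers $c=(c_{a,j})$ defines a character
$\chi^c(h)=\e(\sum c_{a,j}\theta_{a,j}(h))$ of $P$. Put
\[
 w_{a,j}(h)=\e(\theta_{a,j}(h)),\qquad
 Q(h)=\sum_{a,j}\bigl(1-\cos2\pi\theta_{a,j}(h)\bigr)<\infty .
\]

\begin{lem}\label{code}
\begin{enumerate}
\item $w_{a,j}(t^lh)\to1$ as $|l|\to\infty$.
\item If $w_{a,j}(h)=1$ for all $a$ and all large $j$, then $h=0$.
\item There is a constant $C$ with $|h|\le C\,Q(h)$ for all $h\in P$.
\item Every $t$-invariant probability measure on $\Hom(P,S^1)$ is a limit
of finite convex combinations of uniform measures on finite $t$-orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\theta_{a,j}(t^lh)=\theta_{a,j-l}(h)$.

(2) For large $j$ the $\theta_{a,j}(h)$ are integers and so vanish. Thus
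$h_a/g_a$ has no pole with $1\le|t|<\infty$. The symmetric polynomial
$\delta$ has a root in that region and is irreducible, so $g_a$ divides
$h_a$.

(3) Let $\theta'_{a,j}$ be $\theta_{a,j}(h)$ minus a nearest integer. Then
$h_a'=g_a\sum_j\theta'_{a,j}t^j$ lies in $h_a+g_a\Lambda$. Its coefficients
are integers, so
\[
 \|h'_a\|_1\le\|h'_a\|_2^2\le\|g_a\|_1^2\sum_j(\theta'_{a,j})^2 .
\]
Now use $8x^2\le1-\cos2\pi x$ for $|x|\le\frac12$.

(4) Given a character $\chi$, write $\chi(t^je_a)=\e(x_{a,j})$ with
$0\le x_{a,j}<1$. If $g_a=\sum_l g_{a,l}t^l$, the numbers
$c_{a,j}=\sum_lg_{a,l}x_{a,j+l}$ are integers, bounded independently of
$\chi$. Rearranging the sum gives $\chi=\chi^c$. Let $c'$ be the
$N$-periodic family that agrees with $c$ for $0\le j<N$. Then $\chi^{c'}$
has finite orbit, and by exponential decay
\[
 \frac1N\sum_{l=0}^{N-1}\bigl|\chi^{c'}(t^lh)-\chi(t^lh)\bigr|=O_h(1/N)
\]
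uniformly in $\chi$. For each $N$ only finitely many $c'$ occur. Integrate
the orbit measures of the $\chi^{c'}$ against the given measure and let
$N\to\infty$.
\end{proof}

\section{Equidistribution}\label{smoothsec}

Call an automorphism $\psi$ of a module $V$ {\bf independent} if
$\psi^k-t^j$ is invertible for all $k\ge1$ and $j\in\Z$. The next lemma is
a weak analogue of the theorem of Senge and Straus \cite{SS} on digit sums
in two independent bases.

\begin{lem}\label{escape}
Let $\psi$ be independent, let $\Phi\subset V^*\setminus\{0\}$ be finite and
let $R\in\N$. Then there is $k\in\N$ with $|\psi^kh|>R$ for all
$h\in\Phi$.
\end{lem}

\begin{proof}
Call a sequence $r_i\in V^*$ {\it escaping} if each $r_i$ is a sum of a
bounded number of terms $t^jx$, with $x$ in a fixed finite set and with the
least $|j|$ tending to infinity. Differences of escaping sequences are
escaping, and so are their images under $\psi$. A constant escaping
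sequence is zero: clear denominators and apply Lemma \ref{code}(1) and (2).

A subset of $\N$ is {\it piecewise syndetic} if, for some $d$, it contains
arbitrarily long increasing sequences with gaps at most $d$. If finitely
many sets cover $\N$, one of them is piecewise syndetic \cite{Br}. So if
the lemma fails, there are $h\ne0$ and $R$ such that
$S=\{k:|\psi^kh|\le R\}$ is piecewise syndetic. Choose them with $R$
minimal. A diagonal argument gives distinct $k_i\in S$ and an infinite set
$S'\subset\N$ with bounded gaps such that, for each $l\in S'$, we have
$k_i+l\in S$ for all large $i$.

Write $\psi^{k_i}h$ as a shortest sum of terms $\pm t^je_a$, and multiply by
a power $t^{-j_i}$ so that one exponent becomes zero. Pass to a subsequence
on which each term is constant or has exponent tending to $\pm\infty$. Then
\[
 t^{-j_i}\psi^{k_i}h=g+r_i
\]
with $r_i$ escaping, and $g\neq0$ because the sums were shortest. By
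independence these elements are pairwise distinct, so $r_i\ne0$ for large
$i$.

Fix $l\in S'$. For large $i$ we have $|\psi^l(g+r_i)|\le R$. Along a
subsequence, therefore, $\psi^lg+\psi^lr_i=g'+r_i'$ with $r_i'$ escaping
and $|g'|+|r_i'|\le R$. The constant sequence
$\psi^lg-g'=r_i'-\psi^lr_i$ is escaping, hence zero. So $r_i'\ne0$ and
$|\psi^lg|\le R-1$. This holds for every $l\in S'$, which contradicts the
minimality of $R$.
\end{proof}

\begin{prop}\label{smooth}
On every module $V$ there are generic measures $\nu_r\to\lambda_0$ with the
following property. For each $r$ and each independent $\psi$ there is a
sequence $k_s$ with $\psi^{k_s}\nu_r\to\lambda_V$.
\end{prop}

\begin{proof}
Fix a lattice $P$ and $\varepsilon>0$. Let the $c_{a,j}$ be independent
random integers, each the difference of two independent Poisson variables
of mean $\varepsilon/2$. The series defining $\chi^c$ converge almost
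surely. The law of $\chi^c$ is $t$-invariant and has Fourier transform
$\exp(-\varepsilon Q(h))$. Extend this function by zero to $V^*$ to obtain
a measure $\nu$ on $V$. By Lemmas \ref{code}(3) and \ref{escape}, there are
$k_s$ with $\wh\nu(\psi^{k_s}h)\to0$ for all $h\ne0$. That is,
$\psi^{k_s}\nu\to\lambda_V$.

We show that $\nu$ is generic. Let $S\subset P$ be a finitely generated
subgroup. Call a subset of the torus $T=\Hom(S,S^1)$ algebraic if it is the
zero set of an ideal of $\C[S]$. As $\C[S]$ is noetherian, an algebraic set
of positive measure contains a minimal one, say $Y$. Let $\mathcal E$ be
the event $\chi^c|_S\in Y$, and let $\sigma_{a,j}$ add one to $c_{a,j}$.

The probability of $\mathcal E\triangle\sigma_{a,j}^{-1}\mathcal E$ tends
to zero as $j\to\infty$. To see this, approximate $\mathcal E$ by an event
that depends on finitely many coordinates. The error remains small after
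applying $\sigma_{a,j}^{-1}$, uniformly in $j$, because the shifted law has
a density whose distribution does not depend on $j$.

So $Y\cap w_{a,j}^{-1}Y$ has positive measure for large $j$, and minimality
gives $w_{a,j}Y\subset Y$. The closed semigroup generated by these
$w_{a,j}$ is a subgroup of $T$, and it is all of $T$ by Lemma
\ref{code}(2). Hence $Y=T$, and non-zero elements of $\C[P]$ are non-zero
almost everywhere.

Now let $0\ne d\in\C[S]$ with $S\subset V^*$ any finitely generated
subgroup. The product of the translates of $d$ by the characters of the
finite group $S/(S\cap P)$ is a non-zero element of $\C[P]$. It vanishes
wherever $d$ does. So $\nu$ is generic.

Finally define $\nu_r$ from the lattice $\frac1{r!}P$, with $\varepsilon_r$
so small that $\wh\nu_r\to1$ on the countable set $V^*$.
\end{proof}

\chapter{Weighted Forms: the Algebra}\label{algebra}

{\bf A form is a module $V$ with a non-singular, skew-symmetric,
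$t$-invariant pairing $b\colon V\times V\to\Q$. A lagrangian is a submodule
$L=L^\perp$. We write $m(V)=\dim V/\deg\delta$.}

Section \ref{wsec} defines weighted forms. Section \ref{matchsec} obtains
isomorphisms from lagrangians, and Section \ref{flipsec} restricts their
eigenvalues.

\section{Weights, Reductions and Splittings}\label{wsec}

\begin{defi}
A {\bf weighted form} $(V,b,f)$ is a form with a continuous real function
$f$ on its admissible measures, such that $f(\lambda_0)=0$ and the
following holds.
\begin{enumerate}
\item[$(*)$] If $Z\subset C\subset V$ are submodules and
$f(\mu*\lambda_Z)=f(\mu)$ for all admissible $\mu$ on $C$, then
$b(Z,C)=0$.
\end{enumerate}
An isomorphism is a module isomorphism that preserves $b$ and $f$. The
{\bf flip} of $(V,b,f)$ is $(V,-b,-f)$. A {\bf flip-isomorphism} is an
isomorphism of a weighted form with its flip.
\end{defi}

There are two ways to simplify a weighted form.

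{\bf Reduction.} Let $0\ne I\subset I^\perp$ be a submodule such that
$f(\mu*\lambda_I)=f(\mu)$ for all admissible $\mu$ on $I^\perp$. Let
$\pi\colon I^\perp\to I^\perp/I$ be the projection and put
$\bar f=f\circ\pi^!$. Then $\bar f$ is continuous and
$\bar f(\pi\mu)=f(\mu)$. Condition $(*)$ for $\bar f$ follows by taking
preimages. So $I^\perp/I$ is a weighted form, and
$m(I^\perp/I)=m(V)-2m(I)$.

{\bf Splitting.} Let $V$ be an orthogonal sum of at least two non-zero
submodules, with projections $\pi_j$, such that
$f(\mu)=\sum_jf(\pi_j\mu)$ for all admissible $\mu$. The summands, with the
restrictions of $b$ and $f$, are weighted forms.

\begin{defi}
A non-zero weighted form is {\bf prime} if it has no reduction and no
splitting. A finite family $(V_i,b_i,f_i)$ is {\bf null} if $\bigoplus V_i$
has a lagrangian $L$, with projections $p_i\colon L\to V_i$, such that
\begin{equation}\label{null}
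 \sum_if_i(p_i\mu)=0\quad\text{for all admissible $\mu$ on $L$.}
\end{equation}
\end{defi}

Repeated reduction and splitting, discarding zero forms, turns a weighted
form $V$ into finitely many prime forms $U_a$. We call any such family a
{\bf prime decomposition} of $V$. It satisfies
\begin{equation}\label{parity}
 \sum m(U_a)\le m(V),\qquad \sum m(U_a)\equiv m(V)\pmod 2 .
\end{equation}

\begin{lem}\label{stay}
A null family remains null when its members are replaced by prime
decompositions.
\end{lem}

\begin{proof}
For a splitting, keep the same lagrangian. For a reduction by $I$, form
$I^\perp$ in the whole sum. The image $\bar L$ of $L\cap I^\perp$ in
$I^\perp/I$ is a lagrangian. By Lemma \ref{adm}, an admissible measure on
$\bar L$ lifts to one on $L\cap I^\perp$. Apply (\ref{null}) to the lift.
\end{proof}

\section{Null Families}\label{matchsec}

The elimination at the start of the next proof is the finite difference
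method known from the Darmois--Skitovich theorem in probability.

\begin{thm}\label{match}
A null family of prime weighted forms can be divided into pairs, such that
in each pair one member is isomorphic to the flip of the other.
\end{thm}

\begin{proof}
Fix $i$. Put $C=p_i(L)$ and $I=L\cap V_i$. Since $L$ is a lagrangian,
$I=C^\perp$ in $V_i$. For $j\neq i$ put $N_j=\ker p_j$ and $Z_j=p_i(N_j)$.
Let $Z=C\cap\bigcap_{j\ne i}Z_j$, so that $I\subset Z\subset C$. For a set
$S$ of indices other than $i$ write $N_S=\sum_{j\in S}N_j$ and
$Z_S=p_i(N_S)$.

Let $\mu$ be admissible on $C$, with admissible lift $\wt\mu$ on $L$. Apply
(\ref{null}) to $\wt\mu*\lambda_{N_S}$, multiply by $(-1)^{|S|}$ and sum
over $S$. For $j\ne i$ the terms involving $f_j$ cancel, because $p_j(N_S)$
does not depend on whether $j\in S$. What remains is
\[
 f_i(\mu)=-\sum_{S\neq\emptyset}(-1)^{|S|}f_i(\mu*\lambda_{Z_S}).
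\]
Each $Z_S$ on the right contains $Z$. So replacing $\mu$ by $\mu*\lambda_I$
or by $\mu*\lambda_Z$ does not change $f_i(\mu)$. As $V_i$ has no
reduction, $I=0$ and $C=V_i$. Condition $(*)$ then gives $Z=0$.

Put $L_{ij}=L\cap(V_i\oplus V_j)$ and $V_{ij}=p_i(L_{ij})$. The annihilator
of $N_j=L\cap V_j^\perp$ in the whole sum is $L+V_j$. So the annihilator of
$Z_j$ in $V_i$ is $V_i\cap(L+V_j)=V_{ij}$, and $Z=0$ gives
$V_i=\sum_{j\ne i}V_{ij}$. For $j\ne k$ we have $V_{ij}\perp V_{ik}$,
because $L_{ij}\perp L_{ik}$. Since $b_i$ is non-singular, the sum is
direct. Let $\pi_j$ be its projections.

We have shown that $L$ meets every member of the family trivially. Hence
$L_{ij}$ is the graph of an isomorphism $\phi_j\colon V_{ij}\to V_{ji}$,
which carries $b_i$ to $-b_j$. The map $x\mapsto x+\sum_j\phi_j\pi_jx$ sends
$V_i$ into $L$. So for admissible $\mu$ on $V_i$ equation (\ref{null}) gives
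\[
 f_i(\mu)=-\sum_{j\ne i}f_j(\phi_j\pi_j\mu).
\]
For the measure $\pi_j\mu$ this reads
$f_i(\pi_j\mu)=-f_j(\phi_j\pi_j\mu)$. Therefore
$f_i(\mu)=\sum_jf_i(\pi_j\mu)$.

As $V_i$ has no splitting, exactly one $V_{ij}$ is non-zero, and it equals
$V_i$. For this $j$ we have $V_{ji}\neq0$, so $V_{ji}=V_j$ by the same
argument. Then $\phi_j$ is an isomorphism of $V_i$ with the flip of $V_j$.
\end{proof}

\section{Flip-Isomorphisms}\label{flipsec}

\begin{prop}\label{rigid}
Let $\psi$ be an automorphism of a weighted form $(V,b,f)$, and let
$(\alpha,\gamma)$ be a joint eigenvalue of $(t,\psi)$. Then
$\gamma^N=\alpha^k$ for some $N\geq1$ and $k\in\Z$.
\end{prop}

\begin{proof}
The set of joint eigenvalues for which this fails is stable under Galois
conjugation and under $(\alpha,\gamma)\mapsto(\alpha^{-1},\gamma^{-1})$. So
their generalized eigenspaces add up to a $\psi$-invariant submodule $U$,
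defined over $\Q$, on which $b$ is non-singular. On $U$ the automorphism
$\psi$ is independent.

Take $\nu_r$ and $k_s$ for $U$ from Proposition \ref{smooth}, and let $\mu$
be admissible on $U$. Since $|\wh{\mu*\nu_r}|\le|\wh\nu_r|$, we have
$\psi^{k_s}(\mu*\nu_r)\to\lambda_U$. Invariance and continuity of $f$ give
$f(\mu*\nu_r)=f(\lambda_U)$. Letting $r\to\infty$, we get
$f(\mu)=f(\lambda_U)=f(\mu*\lambda_U)$. By $(*)$ the pairing vanishes on
$U$, so $U=0$.
\end{proof}

\begin{cor}\label{flip}
If a weighted form $V$ with $m(V)$ odd has a flip-isomorphism $\phi$, then
$\delta$ is flippable.
\end{cor}

\begin{proof}
Let $\alpha\in E_\delta$ be the class of $t$. Let $V_\pm$ be the
generalized eigenspaces of $t$ in $V\otimes_\Q E_\delta$ for
$\alpha^{\pm1}$. They have dimension $m(V)$, and the involution of
$E_\delta$ exchanges them. So if $u=\det(\phi|V_+)$, then
$\bar u=\det(\phi|V_-)$. The pairing $b$ puts $V_+$ and $V_-$ in duality,
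and $\phi$ changes its sign. Hence $u\bar u=(-1)^{m(V)}=-1$.

By Proposition \ref{rigid} for $\psi=\phi^2$, each eigenvalue of
$\phi|V_+$ has a positive power in $\alpha^\Z$. So does their product $u$.
\end{proof}

\chapter{Weighted Forms: the Geometry}\label{geometry}

{\bf In this chapter $M$ is the result of zero-framed surgery on a knot
$K$, and $F\subset M$ is a capped-off Seifert surface of genus $g$.}

Section \ref{rhosec} defines the $\rho$-invariant of a measure. Section
\ref{linksec} proves that it is a weight, and Section \ref{slicesec} shows
that slice discs give null families.

\section{Betti Numbers and $\rho$-Invariants of Measures}\label{rhosec}

Suppose that $K_1\#\dots\#K_n$ is slice, and let $M_i$ be the zero surgery
on $K_i$. There is a standard cobordism from $\bigsqcup M_i$ to the zero
surgery on the sum. It has $n-1$ one-handles, and $n-1$ two-handles that
identify the meridians. Its union with the exterior of a slice disc is a
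compact oriented $4$-manifold $W$ with
\begin{equation}\label{W}
 \partial W=\bigsqcup M_i,\qquad
 H_1(M_i)\xrightarrow{\ \cong\ }H_1(W)=\Z,
\end{equation}
and with Euler characteristic zero.

Let $Y$ be $M$ or $W$. Write $\wt Y$ and $Y_N$ for its infinite and $N$-fold
cyclic covers, and put $A_Y=H_1(\wt Y;\Z)$. Let $V_Y$ be the
$\delta$-primary part of $H^1(\wt Y;\Q)$. By (A5), $V_M$ is a form under
$b(x,y)=\langle x\cup y,[F]\rangle$, and $m(V_M)=m_\delta(K)$.

Let $\mu$ be a $t$-invariant probability measure on $\Hom(A_Y,S^1)$. Every
measure on $V_Y$ gives one, by means of the evaluation map $A_Y\to V_Y^*$.
The homomorphism
$\pi_1Y\to A_Y\rtimes\Z\to L^\infty(\mu)\rtimes\Z$ pulls the standard trace
back to
\[
 \tau_\mu(\gamma)=
 \begin{cases}
  \wh\mu([\gamma]) & \text{if }\gamma\in\pi_1\wt Y,\\
  0 & \text{otherwise.}
 \end{cases}
\]
Let $\beta_Y(\mu)$ be the total Betti number of this trace, as in (A1).

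\begin{lem}\label{acyclic}
If $\mu$ is admissible on $V_Y$, then $\beta_Y(\mu)=0$.
\end{lem}

\begin{proof}
Let $\mu$ be generic on $C$. Put $\Gamma=C^*\rtimes\Z$, and let
$\mathcal K$ be the skew field of fractions of $\Z\Gamma$. By (A4),
$H_0(Y;\mathcal K)=H_1(Y;\mathcal K)=0$. By duality $M$, and likewise each
$M_i$, is $\mathcal K$-acyclic. Hence
$H_3(W;\mathcal K)\cong H^1(W,\partial W;\mathcal K)=0$, and the Euler
characteristic gives $H_2(W;\mathcal K)=0$.

It remains to show that each non-zero $d=\sum_{j=r}^sd_jt^j\in\Z\Gamma$,
with $d_r,d_s\neq0$, has zero kernel in
$\mathcal N=L^\infty(X(C),\mu)\rtimes\Z$. Then $\mathcal K$ maps to the
algebra of operators affiliated to $\mathcal N$, and (A1) applies.

The element $d$ acts as a field of band matrices on $\ell^2(\Z)$, indexed
by $\chi\in X(C)$. By genericity, the two outer diagonals have no zero
entry for almost all $\chi$. So the projection $\Pi_\chi$ onto the kernel
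has rank at most $s-r$. Each of its infinitely many diagonal entries has
the same integral, namely the $\mathcal N$-trace of $\Pi$. That trace is
therefore zero.
\end{proof}

The case $C=0$ also shows that $H_*(\wt W;\Q)$ is finite-dimensional.

Choose a Riemannian metric on $M$. With the functions $k_s$ and $l_s$ on
$\pi_1M$ from (A2), define
\[
 \rho(\mu)=\frac1{\sqrt\pi}\int_0^\infty s^{-1/2}
 \sum_{\gamma}\bigl(\tau_\mu(\gamma)-\tau_{\lambda_0}(\gamma)\bigr)
 k_s(\gamma)\,ds .
\]
This is a difference of two $\eta$-invariants in the sense of Cheeger and
Gromov. The next argument follows \cite{ChG,LuS}.

\begin{lem}\label{cont}
The integral converges. The function $\rho$ is affine, and it is continuous
at every $\mu$ with $\beta_M(\mu)=0$.
\end{lem}

\begin{proof}
The term $\gamma=1$ vanishes. So by (A2) the integral $\rho_T(\mu)$ over
$(0,T]$ converges and is continuous in $\mu$. The heat trace
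$H_T(\mu)=\sum\tau_\mu(\gamma)l_T(\gamma)$ is continuous too. The spectral
theorem and the inequality
$\pi^{-1/2}\int_T^\infty s^{-1/2}|x|e^{-sx^2}ds\le e^{-Tx^2}$ give
\[
 |\rho(\mu)-\rho_T(\mu)|\le H_T(\mu)+H_T(\lambda_0).
\]
By (A1), $\lim_{T\to\infty}H_T(\mu)\le\beta_M(\mu)$, and
$\beta_M(\lambda_0)=0$. So if $\beta_M(\mu)=0$ and $T$ is large, the right
side is small on a neighbourhood of $\mu$.
\end{proof}

Let $\chi$ be a character of $A_Y$ fixed by $t^N$, and let $\mu_\chi$ be the
uniform measure on its orbit. The characters $\xi$ of $\pi_1Y_N$ that
extend $\chi$ form a circle $S_\chi$, which we give mass one. The trace
$\tau_{\mu_\chi}$ is $1/N$ times the average over $S_\chi$ of the traces of
the induced representations of $\pi_1Y$. Hence
\begin{align}
 N\beta_Y(\mu_\chi)&=\int_{S_\chi}\dim H_*(Y_N;\xi)\,d\xi,\label{betti}\\
 N\rho(\mu_\chi)&=J(\chi)-J(1),\qquad
 J(\chi)=\int_{S_\chi}\rho(M_N,\xi)\,d\xi,\label{orbit}
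\end{align}
where $\rho(M_N,\xi)$ is the Atiyah--Patodi--Singer invariant of (A3).

\section{Linking Forms}\label{linksec}

Livingston and Naik \cite{LN1} use the linking form to show that a
Casson--Gordon signature is non-zero. The average $J$ need not be rational,
so we add a Galois argument.

Write $V=V_M$ and $A=A_M$. Let $p$ be an odd prime that does not divide the
leading coefficient of $\delta$. Then $V_p=\{v\in V:v(A)\subset\Z_{(p)}\}$
is a $t$-invariant $\Z_{(p)}$-lattice in $V$. A given element of $V$ lies
in $V_p$ for all large $p$. Choose $N\geq1$ with $(t^N-1)V_p\subset pV_p$
and put
\[
 G=(t^N-1)^{-1}V_p\supset p^{-1}V_p .
\]
Let $\e_p\colon\Q\to\Q/\Z_{(p)}\cong\Z[1/p]/\Z\subset S^1$ be the natural
map. Each $v\in V$ defines $\chi_v\in X(V)$ by $\chi_v(h)=\e_p(h(v))$.

For $v\in G$ the restriction of $\chi_v$ to $A$ has $p$-power order and is
fixed by $t^N$. Write $\mu_v$ and $J(v)$ for its orbit measure and its
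integral (\ref{orbit}). Let $\xi_v\in H^1(M_N;\Q/\Z_{(p)})$ extend
$v\bmod\Z_{(p)}$ and vanish on the $N$-th power of a fixed meridian. We
also view $\xi_v$ as a character. For $\omega\in\C^\times$ let
$\xi_v\omega$ be its product with the character of
$\pi_1M_N/\pi_1\wt M=\Z$ that sends $1$ to $\omega$. Put
\[
 R(v)=\{\omega\in\C^\times:H_*(M_N;\xi_v\omega)\ne0\}.
\]
Finally let $\ell(v,w)=\langle\xi_v\cup\mathrm{Bock}\,\xi_w,[M_N]\rangle$.
This symmetric bilinear form on $G$ is the linking form of $M_N$, evaluated
on the Bocksteins.

\begin{lem}\label{finite}
Let $v,w\in G$ and $D=8g+8$. With signs that do not depend on $v$ or $w$:
\begin{enumerate}
\item $\ell(v,w)=\pm b(v,(t^N-1)w)$ in $\Q/\Z_{(p)}$;
\item $|R(v)|\le D$ and $\beta_M(\mu_v)=0$;
\item $\e(J(v))$ equals $\e_p(\pm2\ell(v,v))$ times a product of at most
$D$ elements of $R(v)^{\pm1}$.
\end{enumerate}
\end{lem}

\begin{proof}
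(1) Put $T=t^N$, and let $\partial$ be the connecting map of
\[
 0\to C^*(M_N)\to C^*(\wt M)\xrightarrow{T-1}C^*(\wt M)\to0 .
\]
Since $T-1$ is onto, we can represent $w$ by a rational cocycle such that
$u=(T-1)w$ has values in $\Z_{(p)}$. Write $u=(T-1)y$ with $y$ a
$\Z_{(p)}$-cochain. Then $w-y$ descends to $M_N$. Modulo $\Z_{(p)}$ it is a
cocycle, and it differs from $\xi_w$ by a class pulled back from $S^1$. So
$\mathrm{Bock}\,\xi_w=[-dy]=-\partial u$. The class $\partial u$ is, up to
sign, the Gysin image of $u|_F$. Hence
$\ell(v,w)=\pm\langle v\cup u,[F]\rangle$.

(2) The chain complex $C_*(\wt M;\chi_v)$ is defined over
$\Z[\zeta][T^{\pm1}]$ for a root of unity $\zeta\neq1$ of $p$-power order.
Modulo $1-\zeta$ it becomes $C_*(\wt M;\mathbb F_p)$, which is acyclic over
$\mathbb F_p(T)$. So $H_*(\wt M;\chi_v)$ is finite-dimensional, as in
\cite{CG}.

This homology is then carried by a compact set, which powers of $T$ move to
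either side of $F$. By Mayer--Vietoris it is a quotient of $H_*(F;\chi_v)$,
so it has dimension at most $2g+2$. The Wang sequence gives
\begin{equation}\label{wang}
 \sum_{\omega\in\C^\times}\dim H_*(M_N;\xi_v\omega)\le4g+4 .
\end{equation}
Together with (\ref{betti}), this proves (2).

(3) By (A3), the function $s\mapsto\rho(M_N,\xi_v\e(s))$ on $(0,1)$ takes
values in one coset of $\Z$, whose image under $\e$ is
$\e_p(\pm2\ell(v,v))$. It is a step function, with integer jumps $n_i$ at
points $s_i$ such that $\e(s_i)\in R(v)$. By (A3) and (\ref{wang}),
$\sum|n_i|\le D$. Its integral is its final value minus $\sum n_is_i$.
\end{proof}

\begin{prop}\label{weight}
The triple $(V_M,b,\rho)$ is a weighted form.
\end{prop}

\begin{proof}
By Lemmas \ref{acyclic} and \ref{cont}, only $(*)$ needs proof. Let
$Z\subset C$ satisfy its hypothesis, and suppose that $b(z_0,x)\ne0$ with
$z_0\in Z$ and $x\in C$. Take $p$ so large that $z_0,x\in V_p$, that
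$b(z_0,x)$ is a unit in $\Z_{(p)}$, and that $p-1>(8D+1)^{4D}$.

We claim that $\rho(\mu_{v+z})=\rho(\mu_v)$ for $v\in C\cap G$ and
$z\in Z\cap G$. The characters $\chi_v$ and $\chi_{v+z}$ lie in $X(C)$ and
have the same image in $X(C/Z)$. Let $\mu$ and $\mu'$ be limits of their
orbit averages along a common subsequence. These measures on $C$ restrict
to $\mu_v$ and $\mu_{v+z}$, and $\mu*\lambda_Z=\mu'*\lambda_Z$. Take
$\nu_r$ on $C$ from Proposition \ref{smooth}. Then $\mu*\nu_r$ and
$\mu'*\nu_r$ are admissible, so
\[
 \rho(\mu*\nu_r)=\rho(\mu*\nu_r*\lambda_Z)
 =\rho(\mu'*\nu_r*\lambda_Z)=\rho(\mu'*\nu_r).
\]
Lemmas \ref{cont} and \ref{finite}(2) allow us to let $r\to\infty$. This
proves the claim.

Now put $z=z_0/p$ and $v=(t^N-1)^{-1}x$. By Lemma \ref{finite}(1),
$\ell(z,v)$ has order $p$. For every integer $a$, the claim and
(\ref{orbit}) give
\[
 J(av+az)-J(av)-J(az)+J(0)=0 .
\]
Put $R_a=R(av+az)\cup R(av)\cup R(az)\cup R(0)$. By Lemma \ref{finite}(3),
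$\e_p(4a^2\ell(z,v))$ is a product of at most $4D$ elements of
$R_a^{\pm1}$.

For $0<a<p$ choose a field automorphism $\sigma$ of $\C$ that raises all
roots of unity of $p$-power order to the $a$-th power. Then
$\sigma R_1=R_a$. Applying $\sigma^{-1}$, we find that
$\e_p(4a\,\ell(z,v))$ is a product of at most $4D$ elements of
$R_1^{\pm1}$. These are $p-1$ distinct numbers. But there are at most
$(8D+1)^{4D}$ such products, a contradiction.
\end{proof}

\section{Slice Discs}\label{slicesec}

\begin{prop}\label{slice}
If $K_1\#\dots\#K_n$ is slice, the weighted forms of the $K_i$ are a null
family, for any choice of metrics.
\end{prop}

\begin{proof}
Take $W$ as in (\ref{W}). By (A5), the image $L$ of
$V_W\to\bigoplus V_{M_i}$ is a lagrangian. Let $\mu$ be admissible on $L$,
and lift it to an admissible measure $\wt\mu$ on $V_W$. For an invariant
measure $\nu$ on $\Hom(A_W,S^1)$, write $\rho_i(\nu)$ for the
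$\rho$-invariant of its restriction to $M_i$.

Suppose that $\nu=\mu_\chi$, with $\chi$ fixed by $t^N$. Apply the
signature theorem (A3) to $W_N$, average over $S_\chi$ and over $S_1$, and
subtract. The untwisted signature cancels, and each twisted signature is
bounded by the total Betti number. By (\ref{betti}) and (\ref{orbit}),
\[
 \Bigl|\sum_i\rho_i(\nu)\Bigr|\le\beta_W(\nu)+\beta_W(\lambda_0)
 =\beta_W(\nu).
\]
This inequality extends to finite convex combinations of such measures.

The image of $A_W$ in $V_W^*$ lies in a lattice. So by Lemma \ref{code}(4)
such combinations converge to the restriction of $\wt\mu$. By Lemma
\ref{acyclic} and upper semicontinuity, the right side then tends to zero.
By Lemmas \ref{acyclic} and \ref{cont}, the left side tends to
$|\sum_i\rho(p_i\mu)|$. This proves (\ref{null}).
\end{proof}

\chapter{Knots of Finite Order}\label{order}

{\bf From now on $\delta$ is any non-constant symmetric irreducible factor
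of an Alexander polynomial.}

We first construct the homomorphisms $h_\delta$ and then apply them to
classes of order four and of order two.

\section{Integer Lifts of the Fox--Milnor Invariants}

\begin{thm}\label{main}
If $\delta$ is not flippable, there is a homomorphism
$h_\delta\colon\cC\to\Z$ with $h_\delta(K)\equiv m_\delta(K)\pmod2$ and
$|h_\delta(K)|\le m_\delta(K)$ for all $K$.
\end{thm}

\begin{proof}
If $\delta$ has a root $\alpha$ on the unit circle, use Milnor's signature
\cite{Mi1}. This is the signature of the hermitian form $i\,b(x,\bar y)$ on
the generalized $\alpha$-eigenspace of $H^1(\wt M;\C)$. The form is
non-singular of rank $m_\delta(K)$.

Otherwise Chapters \ref{measures}--\ref{geometry} apply. Consider the
isomorphism classes of prime weighted forms $U$ with $m(U)$ odd. By
Corollary \ref{flip}, the flip is an involution of this set without fixed
points. Choose signs $\epsilon(U)=\pm1$ which are opposite on $U$ and on
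its flip. Put $\epsilon(U)=0$ if $m(U)$ is even.

Given $K$, choose a metric on $M$ and a prime decomposition $(U_a)$ of the
weighted form of Proposition \ref{weight}. Define
\[
 h_\delta(K)=\sum_a\epsilon(U_a).
\]
The congruence and the inequality follow from (\ref{parity}).

If $K_1\#\dots\#K_n$ is slice, then Proposition \ref{slice}, Lemma
\ref{stay} and Theorem \ref{match} give $\sum h_\delta(K_i)=0$, whatever
choices are made for the individual knots. For the slice knot $K\#-K$ this
shows that $h_\delta(K)$ is independent of the choices and that
$h_\delta(-K)=-h_\delta(K)$. For $K\#-K'$ it gives concordance invariance.
For $K\#K'\#-(K\#K')$ it gives additivity.
\end{proof}

\begin{cor}
Knots whose Alexander polynomials are irreducible, pairwise distinct and
not flippable form a basis of a free direct summand of $\cC$.
\end{cor}

\begin{proof}
Only finitely many of the corresponding $h_\delta$ are non-zero on any one
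knot. Together they define a homomorphism $\cC\to\bigoplus\Z$, which sends
the given knots to the standard basis up to signs.
\end{proof}

\section{Algebraic Order Four}

\begin{thm}\label{four}
A knot of finite order in $\cC$ has order at most two in $\cG$. Hence
neither $\cC\to\cG$ nor its smooth analogue has a right inverse.
\end{thm}

\begin{proof}
Let $K$ have finite order, and consider its hermitian form $q_\delta$ over
$E_\delta$ from (A6). Its signatures vanish. If it has rank $m$, then
$q_\delta\oplus q_\delta$ has determinant $1$ modulo norms, and the
hyperbolic form of rank $2m$ has determinant $(-1)^m$.

If $m$ is odd, so is $m_\delta(K)$. Then $\delta$ is flippable by Theorem
\ref{main}, and in particular $-1$ is a norm. So the two determinants agree
in all cases, and $q_\delta\oplus q_\delta$ is hyperbolic. As this holds
for every $\delta$, the class of $K\#K$ in $\cG$ is zero.

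A right inverse would send an element of order four in $\cG$ to a knot of
finite order representing it, which is impossible.
\end{proof}

\section{Algebraic Order Two}

\begin{lem}\label{square}
If $\delta$ is flippable, then it has no root on the unit circle, and one
of $t$, $-t$, $-1$ is a square in $E_\delta$.
\end{lem}

\begin{proof}
At a root on the unit circle $u\bar u$ would be positive. For the second
statement we may replace $u$ by an odd power, so that $u^{2^a}=t^k$. Take
$a$ minimal. Since $\pm t^j$ has norm $1$, we have $a\ge1$. If $k$ is odd,
then $t$ is a square. If $k$ is even, minimality gives
$u^{2^{a-1}}=-t^{k/2}$, and comparing norms gives $a\geq2$. So $-t$ or $-1$
is a square.
\end{proof}

Every quadratic Alexander polynomial is, up to sign,
$\delta_k=kt^2-(2k+1)t+k$ for some $k\neq0$.

\begin{cor}\label{quad}
There is a knot of finite concordance order with Alexander polynomial
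$\delta_k$ if and only if $k$ or $4k+1$ is a square. This holds in both
categories.
\end{cor}

\begin{proof}
If $4k+1$ is a square, then $\delta_k$ is the polynomial of a smoothly
slice knot \cite{FM}. If $k=a^2$, it is the polynomial of the two-bridge
knot $C(2a,2a)$, which is amphicheiral and invertible.

Conversely, suppose that such a knot exists and that $4k+1$ is not a
square. Then $\delta_k$ is irreducible, so it is flippable by Theorem
\ref{main}. By Lemma \ref{square} we have $k>0$. Both roots are then real
and positive, and the same lemma gives $t=y^2$ in $E_{\delta_k}$. Now
$y\bar y=\pm1$, and
\[
 (y+\bar y)^2=2+\frac1k\pm2
\]
is the square of a rational number. The upper sign would make the coprime
integers $k$ and $4k+1$ both squares. So $1/k$ is a square.
\end{proof}

For example, $\delta_3=3t^2-7t+3$ defines $\Q(\sqrt{13})$, in which $-1$ is
a norm. Every knot with this polynomial has order two in $\cG$, and every
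knot algebraically concordant to it has infinite order in $\cC$. So
Levine's homomorphism does not split even over the subgroup of elements of
order at most two.

\appendix
\chapter{Tools from Analysis and Knot Theory}\label{tools}

This appendix collects the quoted results in the form in which they are
used.

\medskip\noindent
{\bf (A1) Betti numbers} \cite[Chapters 1, 3 and 8]{Lu}, \cite{Sh}.
Let $Y$ have the homotopy type of a finite complex. Let $\pi_1Y$ map to the
unitary group of a von Neumann algebra $\mathcal N$ with a faithful normal
tracial state $\tau$. Let $\Delta$ be the total combinatorial Laplacian, a
matrix over $\Z\pi_1Y$. The von Neumann dimension of its kernel is
\[
 \beta=\lim_{k\to\infty}\tau\bigl(\tr(1-\Delta/c)^k\bigr),
\]
where $c$ is a large constant independent of $\tau$, and the sequence is
decreasing. So $\beta$ is affine and upper semicontinuous as a function of
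$\tau|_{\pi_1Y}$. It vanishes if $Y$ is acyclic over the algebra of
operators affiliated to $\mathcal N$. For a closed Riemannian manifold it
equals the von Neumann dimension of the space of harmonic forms with these
coefficients.

\medskip\noindent
{\bf (A2) Heat kernels} \cite{CGT,Lo}.
Let $M$ be a closed oriented Riemannian $3$-manifold. Let $B$ be the odd
signature operator on even forms on its universal cover, so that $B^2$ is
the Laplacian. For $\gamma\in\pi_1M$, let $k_s(\gamma)$ and $l_s(\gamma)$
be the integrals over a fundamental domain of the pointwise traces of
$\gamma Be^{-sB^2}$ and $\gamma e^{-sB^2}$. The Gaussian estimates give,
for every $T>0$,
\[
 \sum_\gamma|l_T(\gamma)|<\infty,\qquad
 \int_0^Ts^{-1/2}\sum_{\gamma\ne1}|k_s(\gamma)|\,ds<\infty .
\]
With coefficients as in (A1), the operators $Be^{-sB^2}$ and $e^{-sB^2}$
have von Neumann traces $\sum\tau(\gamma)k_s(\gamma)$ and
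$\sum\tau(\gamma)l_s(\gamma)$.

\medskip\noindent
{\bf (A3) Flat line bundles} \cite{APS}.
For a closed oriented $3$-manifold $Y$ and $\xi\colon\pi_1Y\to S^1$, put
$\rho(Y,\xi)=\eta(B_\xi)-\eta(B)$.
\begin{enumerate}
\item If $Y=\partial W$ and $\xi$ extends over $W$, then
$\rho(Y,\xi)=\sign(W)-\sign(W;\xi)$. This includes topological $W$. Indeed
$W$ becomes smoothable after connected sum with copies of $S^2\times S^2$
and possibly the $E_8$-manifold \cite[\S8.6]{FQ}, and this does not change
the difference.
\item Modulo $\Z$ and up to a universal sign, $\rho(Y,\xi)$ is twice the
self-linking number of the torsion class $c_1(\xi)$. This is the index
theorem for the signature operator twisted by a line bundle over a
bounding $4$-manifold, where the integrand is $p_1/3+2c_1^2$.
\item $\limsup_{\xi'\to\xi}|\rho(Y,\xi')-\rho(Y,\xi)|\le\dim\ker B_\xi
\le\dim H_*(Y;\xi)$.
\end{enumerate}

\medskip\noindent
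{\bf (A4) Skew field coefficients} \cite[\S2]{COT}.
If $\Gamma$ is poly-(torsion-free abelian), then $\Z\Gamma$ is an Ore
domain. Let $\mathcal K$ be its field of fractions. For a finite connected
complex $Y$ and a non-trivial homomorphism $\pi_1Y\to\Gamma$, we have
$H_0(Y;\mathcal K)=0$ and $\dim_{\mathcal K}H_1(Y;\mathcal K)\le b_1(Y)-1$.

\medskip\noindent
{\bf (A5) Milnor duality} \cite{Mi1}.
Suppose that a connected infinite cyclic cover of a compact oriented
$n$-manifold has finite-dimensional rational homology. Then it satisfies
rational Poincar\'e--Lefschetz duality in dimension $n-1$. In particular,
$b$ is non-singular on $H^1(\wt M;\Q)$, where $t$ is an isometry whose
characteristic polynomial is $\Delta_K$ up to a unit. For $W$ as in
(\ref{W}), the image of $H^1(\wt W;\Q)$ in $\bigoplus H^1(\wt M_i;\Q)$ is a
lagrangian. Both statements pass to $\delta$-primary parts for symmetric
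$\delta$.

\medskip\noindent
{\bf (A6) Algebraic concordance} \cite{Le,Mi2}, \cite[Chapter 10]{Sc}.
The group $\cG$ embeds in the direct sum of the Witt groups of hermitian
forms over the fields $E_\delta$. The component $q_\delta$ of a knot $K$
has rank congruent to $m_\delta(K)$ modulo two. By Landherr's theorem,
non-singular hermitian forms over $E_\delta$ are classified by their rank,
their determinant modulo norms and their signatures.

\backmatter
\end{document}
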